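\documentclass[a4paper,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theoremintro}{Theorem}
\renewcommand{\thetheoremintro}{\Alph{theoremintro}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title[Uniqueness of Einstein-Yang-Mills solitons and black holes]{Uniqueness and unstable modes of the Bartnik-McKinnon solitons and coloured black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Einstein-Yang-Mills equations, solitons, black holes, uniqueness, linear instability}

\begin{document}

\begin{abstract}
We consider static, spherically symmetric, asymptotically flat solutions of the purely magnetic $\mathrm{SU}(2)$ Einstein-Yang-Mills equations. It has been known since the early 1990s that for every $n\geq1$ there is a soliton, and a black hole of any prescribed horizon radius, whose Yang-Mills potential has $n$ zeros. We prove that these solutions are unique, which completes their classification. We also prove the conjecture that the $n$-th solution has exactly $n$ unstable gravitational modes, and show that it has no zero mode. Both results come from one comparison argument for the linearized equations. No numerical computation is used.
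\end{abstract}

\maketitle

\section{Introduction}

\subsection{Solitons and coloured black holes}

In the static, spherically symmetric, purely magnetic $\mathrm{SU}(2)$ Einstein-Yang-Mills (EYM) theory, the metric and the connection are
\[
-\sigma^2\mu\,\mathrm dt^2+\mu^{-1}\mathrm dr^2+r^2g_{\mathbb S^2}
\qquad\text{and}\qquad
w\,(\mathrm d\theta\otimes \mathsf e_1+\sin\theta\,\mathrm d\varphi\otimes \mathsf e_2)+\cos\theta\,\mathrm d\varphi\otimes \mathsf e_3 .
\]
Here $\mathsf e_1,\mathsf e_2,\mathsf e_3$ is the standard basis of $\mathfrak{su}(2)$, and $w$, $\sigma$ and $\mu=1-2m/r$ are functions of $r$. With the abbreviation $q=1-w^2$, the field equations are
\begin{equation}\label{eq-eym}
m'=\mu w'^2+\frac{q^2}{2r^2},\qquad (\sigma\mu w')'=-\frac{\sigma qw}{r^2},\qquad \frac{\sigma'}{\sigma}=\frac{2w'^2}{r}.
\end{equation}
The last equation determines $\sigma$ up to a rescaling of $t$ and eliminates it from the second. We therefore regard \eqref{eq-eym} as a system for $(m,w)$. It is invariant under the gauge transformation $w\mapsto-w$.

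\begin{definition}\label{def-regular}
A \textit{regular solution with horizon radius $r_h\geq0$} is a solution $(m,w)$ of \eqref{eq-eym}, smooth on $[r_h,\infty)$, such that $\mu>0$ for $r>r_h$, the mass $m$ is bounded, and either
\begin{itemize}
\item $r_h=0$, and $m=O(r^3)$, $w=\pm1+O(r^2)$ as $r\to0$ (a \textit{soliton}), or
\item $r_h>0$ and $\mu(r_h)=0<\mu'(r_h)$ (a \textit{black hole}).
\end{itemize}
\end{definition}

The regular solutions with constant $w$ are the Minkowski and Schwarzschild spacetimes ($w\equiv\pm1$) and the Reissner-Nordstr\"om spacetimes of unit magnetic charge ($w\equiv0$, $r_h>1$).

\subsection{The pulsation operator}

Spherically symmetric linear perturbations of a regular solution split into two sectors of opposite parity. The even, or \textit{gravitational}, sector is governed by the equation $\partial_t^2\eta+L\eta=0$, where $\eta$ is the perturbation of $w$ and
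\begin{equation}\label{eq-L}
L=-\partial_x^2+\sigma^2\mu\,\frac{3w^2-1}{r^2}+2\,\partial_x^2\log\sigma,\qquad \mathrm dx=\frac{\mathrm dr}{\sigma\mu},
\end{equation}
see \cite{SZ} and \cite[eq.~(3)]{VBLS}. The operator acts on $L^2(\mathrm dx)$, with $x\in(0,\infty)$ for solitons and $x\in\mathbb R$ for black holes. Each negative eigenvalue gives an exponentially growing mode.

\subsection{Past and present}

Regular solutions with non-constant $w$ were discovered numerically, the solitons by Bartnik and McKinnon \cite{BM} and the so-called coloured black holes in \cite{VG1,KM,Bi}. The review \cite{VG2} describes the large literature that followed. Smoller, Wasserman, Yau and McLeod \cite{SWYM,SW,SWY} and Breitenlohner, Forg\'acs and Maison \cite{BFM} then proved the following.
\begin{enumerate}
\item[(E)] For every $r_h\geq0$ and $n\geq1$ there is a regular solution with horizon radius $r_h$ for which $w$ has exactly $n$ zeros.
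\end{enumerate}

Two basic features of the numerical picture have, to our knowledge, remained without proof. The first is that there is only one solution for each $r_h$ and $n$. Local uniqueness is obtained in \cite{BFM}, where the global question is left open. It was raised again by Sobak \cite{So}, who carried the shooting method over to wormholes supported by a phantom field and met the same obstacle. Our first result settles it for solitons and black holes.

\begin{theoremintro}\label{thm-A}
For every $r_h\geq0$ and $n\geq1$ there is, up to the sign of $w$, exactly one regular solution with horizon radius $r_h$ for which $w$ has $n$ zeros. Every regular solution with non-constant $w$ is one of these. For fixed $n$, the horizon value $|w(r_h)|$ is a real analytic function of $r_h\in(0,\infty)$.
\end{theoremintro}

Thus a coloured black hole is determined by its horizon area and one integer, and the branches of solutions neither fold nor bifurcate within the ansatz.

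The second feature is the number of unstable modes. Straumann and Zhou \cite{SZ} found gravitational instabilities numerically, and computations for the lowest solutions suggested that the $n$-th solution has $n$ unstable modes in each sector \cite{LM}. Volkov, Brodbeck, Lavrelashvili and Straumann \cite{VBLS} proved this for the odd sector by means of a residual gauge symmetry. As they explain, their method does not apply to the gravitational sector, where they state the count as a conjecture. Our second result proves that conjecture.

\begin{theoremintro}\label{thm-B}
For a regular solution with $n\geq1$ zeros of $w$, the operator $L$ has exactly $n$ negative eigenvalues. Moreover, $L\eta=0$ has no non-trivial bounded solution.
\end{theoremintro}

Together with \cite{VBLS}, this shows that the $n$-th solution has exactly $2n$ unstable spherically symmetric modes.

For Yang-Mills fields on a fixed black hole background, instability results were obtained in \cite{BK,HH}. Our lower bound on the number of modes adapts an argument used in \cite{BK}, namely Sturm comparison with a derivative of the static solution. The idea of deducing uniqueness from the zeros of the linearized solution is familiar from semilinear elliptic equations \cite{Co,Kw}. The new step is the upper bound on the number of these zeros. It is the difficult one, because the last term in \eqref{eq-L} has no sign and is not small.

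\subsection{First-order initial value problem}

We use the standard local theory of \eqref{eq-eym} at the centre and at the horizon \cite{BFM}. For $r_h=0$, the local solutions with $w(0)=1$ that satisfy the boundary condition of Definition \ref{def-regular} form a family
\[
w=1-pr^2+O(r^4),\qquad m=2p^2r^3+O(r^5),\qquad p\in\mathbb R,
\]
analytic in $(r,p)$. For $r_h>0$, they form a family parametrized by the value $w(r_h)=1-p$, subject to $|q(r_h)|<r_h$, and analytic in $(r,r_h,p)$. In both cases $p=0$ gives $w\equiv1$. The \textit{admissible parameters} form the open interval
\[
\mathscr I=(0,\infty)\quad\text{if } r_h=0,\qquad \mathscr I=\{0<p<1\mid 1-(1-p)^2<r_h\}\quad\text{if } r_h>0 .
\]

Following \cite{BFM,So}, we write $\sigma^2\mu=e^{2\tau}$ and introduce the coordinate $\rho$ by $\mathrm d\rho=\mathrm dr/(r\sqrt\mu)$. A dot denotes $\mathrm d/\mathrm d\rho$. Put
\[
N=\sqrt\mu,\quad v=\dot w,\quad U=\frac vr,\quad T=\frac qr,\quad \nu=\dot\tau,\quad \kappa=\nu+N,\quad h=\nu-N .
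\]
Then \eqref{eq-eym} becomes
\begin{equation}\label{eq-system}
\dot r=rN,\quad \dot N=\nu N-2U^2,\quad \dot w=rU,\quad \dot U=-\nu U-wT,\quad \dot\kappa=1+2U^2-\kappa^2,
\end{equation}
with the constraint
\begin{equation}\label{eq-constraint}
E:=N^2+2N\nu=1+2U^2-T^2 .
\end{equation}
This system is regular across $N=0$. We will also use its consequences
\begin{equation}\label{eq-aux}
\dot v=-hv-qw,\qquad \dot T=-2wU-NT,\qquad \dot\nu=2U^2+T^2-\kappa\nu,\qquad \kappa^2=\nu^2+E .
\end{equation}

We call the centre or the horizon the \textit{inner end}. The centre lies at $\rho=-\infty$, and there
\begin{equation}\label{eq-centre}
q=2pr^2+O(r^4),\qquad v=-2pr^2+O(r^4),\qquad N=1+O(r^2),\qquad \nu=O(r^2).
\end{equation}
We place the horizon at $\rho=0$. With $E_h=1-T(r_h)^2\in(0,1)$, we have
\begin{equation}\label{eq-horizon}
N=\tfrac12E_h\rho+O(\rho^3),\qquad \nu=\rho^{-1}+O(\rho),\qquad v=-\tfrac12(qw)(r_h)\,\rho+O(\rho^3).
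\end{equation}

\subsection{Proof summary and organization}

Throughout, $r_h\geq0$ is fixed. There are four steps.
\begin{itemize}
\item \textit{Classification theorem} (\S\ref{sec-class}). We sort the admissible parameters by the fate of their orbits. This is essentially contained in \cite{BFM}. We include short proofs, which avoid the structural stability arguments questioned in \cite{So}.
\item \textit{Positivity theorem} (\S\ref{sec-bounds} and \S\ref{sec-positivity}). We derive bounds that hold on all regular orbits, uniformly in $n$ and $r_h$. They imply that a certain explicit function $\mathcal H$ is non-negative.
\item \textit{Oscillation theorem} (\S\ref{sec-oscillation}). The linearized equations reduce to a planar system. The inequality $\mathcal H\geq0$ says that an explicit vector, built from $(w,\dot w)$, rotates at least as fast as the solutions of that system. It follows that $\partial_pw$ has exactly $n$ zeros and is unbounded. This gives Theorem \ref{thm-B}.
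\item \textit{Neighbourhood theorem} (\S\ref{sec-uniqueness}). As $p$ increases, every regular orbit is therefore crossed transversally and in the same direction. A counting argument gives Theorem \ref{thm-A}.
\end{itemize}

We write $f_+=\max(f,0)$. The singular inner end is always handled by the following observation.

\begin{lemma}\label{lem-sign}
Let $F$ be locally Lipschitz on an open interval and let $\dot F\geq-cF$ almost everywhere, with $c$ continuous. Suppose that $c\geq0$ near the left endpoint and $\liminf F\geq0$ there. Then $F\geq0$.
\end{lemma}

\begin{proof}
If $F$ is negative at some point, it is negative at all earlier points. It is then non-decreasing near the left endpoint, so its limit there is negative.
\end{proof}

\section{Classification of solutions}\label{sec-class}

By the \textit{orbit} of $p\in\mathscr I$ we mean the solution on the maximal interval, starting at the inner end, on which $N>0$ and $|w|<1$. We denote the right endpoint of this interval by $\rho_+$.

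The functions $w$ and $v$ have no common zero, and $\ddot w=-qw$ when $v=0$. Hence
\begin{equation}\label{eq-maxima}
\text{every zero of $v$ on an orbit is a strict local maximum of $|w|$.}
\end{equation}

\begin{lemma}\label{lem-basic}
Every orbit satisfies $\kappa\geq1>N$ and
\begin{equation}\label{eq-basic}
r\nu\geq2|U|+2wU,\qquad N^2+U^2\leq1 .
\end{equation}
\end{lemma}

\begin{proof}
Since $m>0$, we have $N<1$. Lemma \ref{lem-sign} and $\dot\kappa\geq-(\kappa+1)(\kappa-1)$ give $\kappa\geq1$, so $\nu>0$. The functions $F_\pm=r\nu-2U(w\pm1)$ satisfy
\[
\dot F_\pm=-\nu F_\pm+T(w\pm1)^2,
\]
so they are non-negative by Lemma \ref{lem-sign}. This is the first inequality in \eqref{eq-basic}, and it implies $\nu\geq T|U|$. For $F=1-N^2-U^2$ we then find
\begin{align*}
\dot F&=-NF+N(U^2+T^2)+2\nu U^2+2wTU\\
&\geq-NF+2T|U|(N+U^2-1)\geq-(N+2T|U|)F ,
\end{align*}
and Lemma \ref{lem-sign} applies once more.
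\end{proof}

\begin{theorem}[Classification theorem]\label{thm-class}
Each $p\in\mathscr I$ belongs to exactly one of the following sets, where $n\geq1$ denotes the number of zeros of $w$ on the orbit.
\begin{enumerate}
\item[$\mathscr E_n$:] Escaping: $\rho_+<\infty$ and $|w(\rho_+)|=1$.
\item[$\mathscr C$:] Crashing: $\rho_+<\infty$ and $N(\rho_+)=0$.
\item[$\mathscr O$:] Oscillatory: $\rho_+=\infty$ and $w$ has infinitely many zeros.
\item[$\mathscr R_n$:] Regular: $\rho_+=\infty$, and as $\rho\to\infty$ we have $r\to\infty$, $w\to(-1)^n$ and
\begin{equation}\label{eq-infinity}
\frac{qw}{v}\to2,\qquad \frac{\dot v}{v}\to-1,\qquad q,\,v=O(r^{-3/4}),\qquad 1-N,\ \nu=O(r^{-1}).
\end{equation}
\end{enumerate}
The sets $\mathscr E_n$ and $\mathscr C$ are open, and $\mathscr O$ does not meet the closure of any $\mathscr E_n$. Up to the sign of $w$, the regular solutions with non-constant $w$ are exactly the orbits in $\bigcup_{n\geq1}\mathscr R_n$.
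\end{theorem}

\begin{proof}
By Lemma \ref{lem-basic}, $N$ and $U$ are bounded. Since $\dot\kappa\leq3-\kappa^2$, so is $\kappa$ away from the inner end. If $\rho_+<\infty$, the solution of \eqref{eq-system} therefore extends past $\rho_+$, and $|w|=1$ or $N=0$ there. The constraint excludes both at once. In the first case $v(\rho_+)\neq0$, since $w$ is not constant, and $w$ has a zero by \eqref{eq-maxima}. In the second case $N$ changes sign, since $Ne^{-\tau}$ has derivative $-2U^2e^{-\tau}$. The zeros of $w$ are simple, so the claims about openness and closures follow from continuous dependence on $p$.

Suppose that $\rho_+=\infty$ and $w$ has finitely many zeros. By \eqref{eq-maxima}, $w$ is eventually monotone, so $v$ is integrable at infinity. Since $|\dot v|\leq C|v|+1$, we get $v\to0$. Hence $U\to0$ and $\kappa\to1$. Moreover $T$ has a limit $T_\infty$, and \eqref{eq-constraint} gives $N\to1-T_\infty$. Thus $N\to0$ if $r$ is bounded and $N\to1$ otherwise. In both cases $h^2\to1$.

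By the equation $\ddot w+h\dot w+qw=0$, the limit of $w$ is $0$ or $\pm1$. It is not $0$, because this equation is oscillatory when $h^2\to1$ and $q\to1$. So $w\to\pm1$, $N\to1$, $r\to\infty$ and $h\to-1$. By \eqref{eq-maxima}, $w$ has at least one zero. The function $b=qw/v$ is finite and positive for large $\rho$, and
\[
\dot b=b^2+hb+1-3w^2 .
\]
The limiting right-hand side is $(b-2)(b+1)$, which forces $b\to2$. Hence $\dot v/v\to-1$ and $\dot q/q\to-1$. This gives the decay of $q$ and $v$, then the boundedness of $m$, and then the rest of \eqref{eq-infinity} by \eqref{eq-constraint}. In particular the orbit is a regular solution.

Conversely, take a regular solution with non-constant $w$. Then $\int U^2\,\mathrm dr<\infty$ and $\mu\to1$, so $\sigma$ and $e^\tau$ are bounded. If $p<0$, or if $w$ leaves $(-1,1)$, the solution enters the region $\{|w|>1,\ wv>0\}$. In this region $e^\tau|U|$ increases, so the region is invariant and $|U|$ stays bounded away from zero. This is impossible. So, up to sign, the solution is an orbit with $\rho_+=\infty$.

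It remains to exclude $\mathscr O$. By \eqref{eq-basic} and \eqref{eq-constraint} we have $h\to-1$. Hence $F=2v^2-q^2>-1$ eventually satisfies $\dot F=-4hv^2\geq2v^2$. Each later passage of $w$ through a small fixed neighbourhood of $0$ increases $F$ by at least a fixed amount. Once $F>0$, the function $v$ has no more zeros. So $w$ has finitely many zeros.
\end{proof}

\section{Bounds for regular orbits}\label{sec-bounds}

From here to the end of \S\ref{sec-oscillation} we fix an orbit in $\mathscr R_n$. By \eqref{eq-maxima}, $v$ has exactly $n-1$ zeros, which interlace the zeros of $w$. The zeros of $wv$ cut the domain into $2n$ open intervals. We call such an interval \textit{descending} if $wv<0$ on it, and \textit{ascending} if $wv>0$. The two types alternate, and the first interval is descending.

\begin{lemma}\label{lem-bounds}
On the whole orbit,
\[
E\leq\tfrac43,\qquad T^2\leq2q,\qquad U^2\leq\tfrac9{14}.
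\]
Moreover, $U^2\leq2q$ on descending intervals, and $\kappa\leq2$ on ascending intervals.
\end{lemma}

\begin{proof}
\textit{The bound on $E$.} The limits of $E$ at both ends are at most $1$. At a maximum with $E>1$ we have $0=\dot E=2NT^2-4\nu U^2$. Then \eqref{eq-constraint} and \eqref{eq-basic} give
\[
0<E-1=U^2\Big(3-\frac E{N^2}\Big)\leq(1-N^2)\Big(3-\frac E{N^2}\Big).
\]
This rearranges to $E\leq N^2(4-3N^2)\leq\frac43$.

\textit{The bound on $T$.} Put $\beta=T^2/q=q/r^2$, $Y=U/T$ and $F=\dot\beta/(2\beta)=-wY-N$. From $\dot Y=-hY-w+2wY^2$ and the constraint we get
\begin{equation}\label{eq-beta}
\dot F=q(\beta-1-Y^2)-(h+4N+2F)F .
\end{equation}
Suppose that $\sup\beta>2$. At infinity, $\beta\to0$. At the inner end, $\beta$ has a finite limit, $F\to0$, and $Y^2$ tends to $0$ or $1$. If the limit of $\beta$ there exceeds $2$, then \eqref{eq-beta} and Lemma \ref{lem-sign} show that $\beta$ is initially non-decreasing. So in every case the supremum is attained at an interior point. At that point $N=-wY$, and \eqref{eq-beta} gives $Y^2\geq\beta-1>1$. Hence $N^2+U^2=Y^2(w^2+\beta q)>1$, which contradicts \eqref{eq-basic}.

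\textit{The bounds on $U$.} At the left end of a descending interval, the limit of $U^2/q=\beta Y^2$ is at most $2$. On the interval,
\[
\frac12\frac{\mathrm d}{\mathrm d\rho}\log\frac{U^2}q=-\nu+|w|\Big(\frac1{|Y|}-|Y|\Big).
\]
If $U^2/q\geq2$, then $|Y|\geq1$ and the right-hand side is negative. So $U^2\leq2q$.

The function $U^2$ tends to $0$ at both ends. At its maximum we have $r\nu U=-wq$, so $wU<0$, and \eqref{eq-basic} yields $2U^2\leq|w|+w^2$. Also $2U^2=E-1+T^2\leq\frac73-2w^2$. If $2U^2>\frac97$, the second inequality gives $w^2<\frac{11}{21}$. Then $|w|+w^2<\frac34+\frac{11}{21}<\frac97$, which contradicts the first.

\textit{The bound on $\kappa$.} For $\kappa\geq2$ we have $\dot\kappa\leq3-\kappa^2\leq-(\kappa-1)^2$. So $\kappa\leq2$ everywhere for a soliton, and $\kappa\leq2$ for $\rho\geq1$ for a black hole. In the latter case, $a=-v/w$ starts at $0$ and satisfies $\dot a=q-ha+a^2\leq(1+a)^2$ up to the first zero of $w$. This zero therefore lies in $\rho\geq1$.
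\end{proof}

On each descending or ascending interval we put
\[
a=\Big|\frac vw\Big|,\qquad b=\Big|\frac{qw}v\Big|,\qquad B=a+b-\kappa,\qquad X=\nu^2-T^2,\qquad \lambda=N\nu .
\]
Note that $ab=q$, that $\kappa^2=1+2U^2+X$, and that $0<\lambda\leq E/2\leq\frac23$.

\begin{lemma}\label{lem-barrier}
On descending intervals, $B\geq NX_+$.
\end{lemma}

\begin{proof}
On such an interval, $\dot a=q-ha+a^2$ and $\dot b=2w^2-q+hb-b^2$. Adding these and subtracting $\dot\kappa$, we obtain two expressions for the same quantity:
\begin{align}
\dot B+\kappa B&=(b-a-N)^2+(1-N^2-U^2)+(2q-U^2)-2bB\label{eq-B1}\\
&=1-2U^2+\nu^2-(B+N)^2+2a(a-h).\label{eq-B2}
\end{align}
At the centre $B\to0$, while $B\to\infty$ at the horizon and at a zero of $v$. So \eqref{eq-B1} and Lemmas \ref{lem-sign}, \ref{lem-basic} and \ref{lem-bounds} give $B\geq0$.

Next, $B>NX$ near the left end of the interval. This is clear at a zero of $v$. Near the centre it holds because $X<0$ by \eqref{eq-centre}. At the horizon, \eqref{eq-horizon} gives $\rho B\to1$ and $\rho NX\to E_h/2$. It is therefore enough to show that the derivative $\Delta$ of $B-NX$ is positive at any point where $B=NX$. At such a point $X\geq0$.

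From \eqref{eq-system}, \eqref{eq-aux} and $\nu-b=a-N-B$ we get
\[
\frac{\mathrm d}{\mathrm d\rho}(NX)+\kappa NX=4NU^2(a-N-B)-(N^2+2U^2)X .
\]
Subtracting this from \eqref{eq-B2} and setting $B=NX$ gives
\[
\Delta=1-N^2-2U^2+\nu^2+4N^2U^2+2a(a-h-2NU^2)+X(2U^2+4N^2U^2-N^2-N^2X).
\]
Now $2a(a-h-2NU^2)\geq-\frac12(h_++2NU^2)^2$, $U^2\leq1$ and $N^2X\leq\lambda^2$. Hence
\[
\Delta\geq1-N^2-2U^2+2N^2U^2+\nu^2-\tfrac12h_+^2-2h_+NU^2+X(2U^2-N^2-\lambda^2).
\]

If $h\leq0$, we substitute $\nu^2=T^2+X$ and use the constraint to get
\[
\Delta\geq\big[1-N^2-2U^2+T^2+2N^2U^2\big]+X\big[2\lambda-\lambda^2+T^2\big].
\]
The second bracket is positive. The first is at least $2-E-N^2>0$ if $N^2\leq\frac12$, and at least $1-N^2-U^2+T^2>0$ otherwise.

If $h>0$, we use $\nu^2-\frac12h^2=\frac12+U^2+\frac12X-N^2$ and $0<2hN=E-3N^2\leq\frac43-3N^2$ to get
\[
\Delta\geq\big[\tfrac32-2N^2-\tfrac73U^2+5N^2U^2\big]+X\big[\tfrac12+2U^2-N^2-\lambda^2\big].
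\]
The first bracket is affine in $U^2$. It is positive at $U^2=0$ since $N^2<\frac49$, and it equals $\frac{17}{14}N^2$ at $U^2=\frac9{14}$. For the second bracket, observe that $N^2\leq2\lambda(1-\lambda)$. This follows from $N^2<\lambda$ if $\lambda\leq\frac12$, and from $N^2=E-2\lambda\leq\frac13$ if $\frac12\leq\lambda\leq\frac23$. Hence $N^2+\lambda^2\leq E/2\leq\frac12+U^2$. So $\Delta>0$ in both cases.
\end{proof}

\section{Positivity theorem}\label{sec-positivity}

We introduce the positive functions
\begin{equation}\label{eq-DG}
\begin{aligned}
D&=\kappa^2-1+2N\nu, &\qquad S&=2U^2+T^2+\nu^2=\kappa^2-1+2T^2,\\
G&=D+\tfrac32, & J&=\tfrac12E+U^2+N^2S .
\end{aligned}
\end{equation}
Let $\phi=w$ on descending intervals and $\phi=w\sqrt q$ on ascending intervals. Define $j$, $\xi$ and $\gamma$ by
\begin{equation}\label{eq-jgamma}
j=\frac{\dot\phi}\phi-\frac{\dot v}v,\qquad \xi=\frac j{NG},\qquad -\ddot\phi-h\dot\phi+(3w^2-1)\phi=6U^2\gamma\,\phi .
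\end{equation}
Using $\dot v=-hv-qw$, we find
\begin{align}
j&=-(B+2N), & \gamma&=\frac{w^2}{3U^2} &&\text{(descending)},\label{eq-desc}\\
j&=b+\frac1b+h-\frac{2wU}T, & \gamma&=\frac{3-2w^2}{6T^2}+\frac{w^2}{6U^2} &&\text{(ascending)}.\label{eq-asc}
\end{align}

\begin{theorem}[Positivity theorem]\label{thm-positivity}
On every descending or ascending interval,
\[
\mathcal H:=J\xi^2-\xi+\gamma-1\geq0 .
\]
\end{theorem}

The meaning of $\mathcal H$ is explained by Lemma \ref{lem-riccati} below. Given the bounds of \S\ref{sec-class} and \S\ref{sec-bounds}, the proof is purely algebraic.

\subsection{Proof on descending intervals}

Put $u=-1/\xi=NG/(B+2N)>0$. Since $\gamma\geq0$, it suffices to show that $u(u-1)\leq J$, and we may assume that $u>1$. With $s=U^2+\lambda$ we have
\[
G=\tfrac32+2s+X,\qquad J=s+N^2\big(\tfrac12+2U^2\big)+N^2(T^2+\nu^2).
\]
Let $\alpha=1+\frac12X_+$. Lemma \ref{lem-barrier} gives $u\leq1+(s-\frac14)/\alpha$, so
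\begin{equation}\label{eq-u}
\alpha\,u(u-1)\leq\big(s+\tfrac34\big)\big(s-\tfrac14\big)=s+\big(s-\tfrac34\big)\big(s+\tfrac14\big).
\end{equation}

Since $T^2\leq2$, we have $\alpha\geq\frac12\nu^2$. We also have
\[
\alpha(T^2+\nu^2)\geq\big(1+\min(1,T^2)\big)\nu^2\geq\big(\tfrac23+2U^2\big)\nu^2 .
\]
The first inequality is clear for $X\leq0$. For $X>0$ it follows from $\alpha(2T^2+X)\geq2T^2+(1+T^2)X$. The second inequality follows from $E\leq\frac43$ and $U^2\leq\frac9{14}$. Therefore $\alpha J\geq s+(\frac{11}{12}+3U^2)\lambda^2$. Subtracting \eqref{eq-u}, we get
\[
\alpha\big(J-u(u-1)\big)\geq\big(3U^2-\tfrac1{12}\big)\lambda^2-\big(2U^2-\tfrac12\big)\lambda+\big(\tfrac34-U^2\big)\big(\tfrac14+U^2\big).
\]
The right-hand side is concave in $U^2$. Its values at $U^2=0$ and $U^2=\frac9{14}$ are
\[
-\tfrac1{12}\lambda^2+\tfrac12\lambda+\tfrac3{16}\qquad\text{and}\qquad\tfrac{155}{84}\lambda^2-\tfrac{11}{14}\lambda+\tfrac{75}{784}.
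\]
The first is positive for $0\leq\lambda\leq\frac23$, and the second has negative discriminant. \qed

\subsection{Proof on ascending intervals}

By symmetry, let $w,U>0$. The first inequality in \eqref{eq-basic} then reads
\begin{equation}\label{eq-TU}
2TU\leq\nu(1-w).
\end{equation}
With $\ell=2wU/T$, we obtain from \eqref{eq-asc} and \eqref{eq-TU}
\begin{equation}\label{eq-ell}
j\geq2+h-\ell,\qquad \frac\ell\nu\leq\frac{w(1-w)}{T^2}\leq\gamma .
\end{equation}

\medskip
\noindent\textit{Case 1: $j\leq0$.} Then $\ell\geq2+h>\nu$, so $\gamma>1$. Since $\xi\leq0$, we get $\mathcal H>0$.

\medskip
\noindent\textit{Case 2: $N\geq\frac23$.} Since $S\geq2T^2$, we have $J=\frac12+2U^2-\frac12T^2+N^2S\geq\frac12$. It is enough to show that $\gamma\geq\frac32$, because then $\mathcal H\geq\frac12(\xi-1)^2$.

We have $\frac89\leq2N-N^2\leq E\leq\frac43$ and $E\geq\frac49+\frac43\nu$. Together with \eqref{eq-TU}, this gives
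\[
2T^2(T^2+E-1)=4T^2U^2\leq\nu^2\leq\big(\tfrac34E-\tfrac13\big)^2\leq\tfrac23\big(E-\tfrac23\big).
\]
The last inequality holds at $E=\frac89$ and at $E=\frac43$, and hence in between. Comparing the two ends of the chain shows that $T^2\leq\frac13$. If $E\leq1$, then $2U^2\leq T^2$, so $\gamma\geq1/(2T^2)\geq\frac32$. If $E\geq1$, then
\[
\frac{U^2}{T^2}=\frac12+\frac{E-1}{2T^2}\geq\frac32\Big(E-\frac23\Big)\geq\frac94\nu^2,
\qquad\text{so}\qquad
\gamma\geq\frac{1-w}{2T^2}\geq\frac U{T\nu}\geq\frac32 .
\]

\medskip
\noindent\textit{Case 3: $j>0$ and $N\leq\frac23$.} Put $z=G/j>0$. Since $E=2N\kappa-N^2$, we have
\begin{equation}\label{eq-zH}
z^2\mathcal H=(\kappa-z)\Big(\frac1N+\kappa+z\Big)-\frac32+2T^2+\frac{U^2}{N^2}+\gamma z^2 .
\end{equation}
Let $\epsilon=\kappa-1$, which lies in $[0,1]$ by Lemmas \ref{lem-basic} and \ref{lem-bounds}. Define
\[
\bar N=\max\big(N,\tfrac12\big),\qquad z_1=\kappa+\big(\bar N-\tfrac12\big)(1+2\epsilon),\qquad d=(z-z_1)_+ .
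\]
We have $G-\kappa(2+h)=(N-\frac12)(2+h+3\epsilon)$ and $2+h\geq3-2N\geq\frac53$. Hence $G\leq z_1(2+h)$, and \eqref{eq-ell} gives
\begin{equation}\label{eq-d}
d\leq\frac{z\ell}{2+h}.
\end{equation}
We use \eqref{eq-d} in two ways.

First, we claim that $4\bar N\nu\leq2+h$. For $N\leq\frac12$ this is the inequality $\kappa\leq2$. For $\frac12\leq N\leq\frac23$, the bound $E\leq\frac43$ gives
\[
4N\nu-h\leq\frac83-\frac2{3N}+\Big(\frac32N-2N^2\Big)\leq\frac83-1+\frac14<2 .
\]
So \eqref{eq-d} and \eqref{eq-ell} imply
\begin{equation}\label{eq-d1}
2zd\leq\frac{w(1-w)z^2}{2\bar NT^2}.
\end{equation}

Second, we claim that
\begin{equation}\label{eq-d2}
\Big(\frac1N-\frac1{\bar N}\Big)(z-\kappa)\leq\Big(\frac1{N^2}-\frac1{\bar N^2}\Big)U^2+\frac{w^2z^2}{9T^2}.
\end{equation}
This is trivial for $N\geq\frac12$. For $N<\frac12$ we have $z_1=\kappa$, so by \eqref{eq-d} the left-hand side is at most
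\[
\Big(\frac1N-2\Big)\frac{2zwU}{(3-2N)T}\leq\Big(\frac1{N^2}-4\Big)U^2+\frac{1-2N}{(1+2N)(3-2N)^2}\,\frac{w^2z^2}{T^2}.
\]
The claim follows since $(3-2N)^2\geq9(1-2N)$.

Now set $y=w/\bar N$ and insert \eqref{eq-asc}, \eqref{eq-d1} and \eqref{eq-d2} into \eqref{eq-zH}. This gives
\[
z^2\mathcal H\geq(\kappa-z)\Big(\frac1{\bar N}+\kappa+z\Big)-\frac32+2zd+\Big[2T^2+\frac{Qz^2}{2T^2}\Big]+\Big[\frac{U^2}{\bar N^2}+\frac{w^2z^2}{6U^2}\Big],
\]
where
\[
Q=1-y+\big(\bar N-\tfrac89\bar N^2\big)y^2\geq1-y+\tfrac{22}{81}y^2\geq\big(\tfrac{11}{12}-\tfrac25y\big)^2 .
\]
The last step holds because $\frac{23}{144}-\frac4{15}y+\frac{226}{2025}y^2$ has negative discriminant. By the inequality of arithmetic and geometric means, the first square bracket is at least $(\frac{11}6-\frac45y)z$, and the second is at least $2yz/\sqrt6\geq\frac45yz$. Therefore
\[
z^2\mathcal H\geq\psi(z)+2zd,\qquad \psi(z):=(\kappa-z)\Big(\frac1{\bar N}+\kappa+z\Big)-\frac32+\frac{11}6z .
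\]

The function $\psi$ is concave and $\psi(0)>0$. The number $d_1=z_1-\kappa\geq0$ satisfies $d_1\leq\frac16(1+2\epsilon)$ and $d_1/\bar N\leq\frac14(1+2\epsilon)$. Hence
\[
\psi(z_1)=\frac13+\frac{11}6\epsilon-d_1\Big(\frac1{\bar N}+\frac16+2\epsilon+d_1\Big)\geq\frac1{36}+\frac56\epsilon-\frac79\epsilon^2\geq\frac1{36}.
\]
So $\mathcal H>0$ if $z\leq z_1$. If $z>z_1$, then
\[
\psi(z)+2zd=\psi(z_1)+d\Big(d+\frac{11}6-\frac1{\bar N}\Big)\geq\frac1{36}+d^2-\frac d6>0 .
\]
This completes the proof of Theorem \ref{thm-positivity}. \qed

\section{Oscillation theorem}\label{sec-oscillation}

Let $\delta$ denote the derivative $-\partial/\partial p$ at fixed $r$, evaluated on our regular orbit, and put $\eta=\delta w$. Then $\eta=r^2+O(r^4)$ at the centre, and $\eta(r_h)=1$ at the horizon.

\begin{theorem}[Oscillation theorem]\label{thm-oscillation}
On an orbit in $\mathscr R_n$, the function $\eta$ has exactly $n$ zeros in $(r_h,\infty)$. There is a constant $A>0$ such that
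\[
r^{-2}(\eta,r\eta')\to(-1)^nA\,(1,2)\qquad\text{as } r\to\infty .
\]
\end{theorem}

\subsection{The linearized system}

Put $Z=2U^2/N=\dot\sigma/\sigma$. Equations \eqref{eq-system}--\eqref{eq-aux} give $\dot h=6U^2-D$ and
\begin{equation}\label{eq-identities}
\begin{gathered}
\ddot v+h\dot v=(3w^2-1-6U^2+D)\,v,\\
\dot Z=Z\Big(\frac{2\dot v}v+Z-\nu-2N\Big),\qquad \dot D=3NS-(2\nu+N)D .
\end{gathered}
\end{equation}

Linearizing the first equation of \eqref{eq-eym} and using the other two gives $(\sigma\,\delta m)'=(2\sigma\mu w'\eta)'$. Both functions vanish at $r_h$, so $\delta m=2\mu w'\eta$. Equivalently, $\delta N=-2U\eta/r$. Let
\[
\Pi=\delta v,\qquad \omega=\omega(\eta,\Pi)=v\Pi-\dot v\eta .
\]
The constraint can be written as $3N^2+2Nh=1+(2v^2-q^2)/r^2$. Its linearization is
\[
r^2N\,\delta h=2\omega+6Nv\eta .
\]
For any function $f$ of the solution we have $\frac{\mathrm d}{\mathrm d\rho}\delta f=\delta(\dot f)-\dot f\,\delta N/N$. Applying this to $w$ and $v$, we obtain the planar system
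\begin{equation}\label{eq-linear}
\dot\eta=\Pi+Z\eta,\qquad \dot\Pi=-(h+Z)\Pi+W\eta,\qquad W=3w^2-1-6U^2+\frac{4v\dot v}{r^2N}.
\end{equation}
By \eqref{eq-identities} and \eqref{eq-linear},
\begin{equation}\label{eq-omega}
\dot\omega=-(h+Z)\,\omega-Dv\eta .
\end{equation}
Consequently, wherever $v\neq0$ and $\omega\neq0$, the quotient $k=v\eta/\omega$ solves the Riccati equation
\[
\mathcal P[k]:=\dot k-1-\Big(h+2Z+\frac{2\dot v}v\Big)k-Dk^2=0 .
\]

\begin{lemma}\label{lem-riccati}
Let $k_*=1/j-Z/G$. At all points with $wv\neq0$ and $j\neq0$,
\[
\mathcal P[k_*]=\frac{6U^2}{j^2}\,\mathcal H\geq0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq-jgamma} and the equation for $v$ in \eqref{eq-identities}, the function $k_1=1/j$ satisfies
\[
\dot k_1=1+\Big(h+\frac{2\dot v}v\Big)k_1+\big(D+6U^2(\gamma-1)\big)k_1^2 .
\]
Using the equation for $Z$ and $G-D=\frac32$, we get
\[
\mathcal P[k_*]=6U^2(\gamma-1)k_1^2-\frac{3Z}Gk_1+\frac Z{G^2}\Big(\dot G+(2\nu+N)G+\frac32Z\Big).
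\]
By the equation for $D$, the last parenthesis equals $3J/N$. Substituting $Z=2U^2/N$ gives the identity. The sign follows from Theorem \ref{thm-positivity}.
\end{proof}

\begin{remark*}
With $G=D$, the term linear in $k_1$ would disappear. That term is favourable on descending intervals and unfavourable on ascending ones. The constant $\frac32$ in $G$ balances the two.
\end{remark*}

\subsection{Proof of the oscillation theorem}

By \eqref{eq-infinity}, $re^{-\rho}$ has a positive limit, and the coefficient matrix of \eqref{eq-linear} converges exponentially fast to $\left(\begin{smallmatrix}0&1\\2&1\end{smallmatrix}\right)$. Levinson's theorem on integrable perturbations of constant systems \cite[Ch.~3, Thm.~8.1]{CL} shows that, for some constant $c\neq0$, either
\begin{equation}\label{eq-alternative}
r^{-2}(\eta,\Pi)\to c\,(1,2)\qquad\text{or}\qquad r\,(\eta,\Pi)\to c\,(1,-1).
\end{equation}

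\medskip
\noindent\textit{Step 1: $\eta$ has at least $n$ zeros.} The zeros of $v$ cut the domain into $n$ open intervals. Suppose that $\eta$ has no zero in one of them. After changing the sign of $(\eta,\Pi)$ if necessary, $v\eta>0$ there. By \eqref{eq-omega}, the function $\Omega=\sigma e^\tau\omega/r$ is strictly decreasing on this interval.

The limit of $\Omega$ at the left endpoint is non-positive. At a zero of $v$ this holds because $\omega=-\dot v\eta$, and at the inner end the limit is $0$ by \eqref{eq-centre} and \eqref{eq-horizon}. The limit at the right endpoint is non-negative. At a zero of $v$ this holds for the same reason. At infinity, either $\omega=v\eta\,(3+o(1))>0$ or $\Omega\to0$, according to the two cases of \eqref{eq-alternative}. This is a contradiction.

\medskip
\noindent\textit{Step 2: a comparison vector.} We measure angles clockwise, so that $(\eta,\Pi)$ is a positive multiple of $(\cos\vartheta,-\sin\vartheta)$. By \eqref{eq-linear},
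\begin{equation}\label{eq-angle}
\dot\vartheta=\mathcal A(\rho,\vartheta):=\sin^2\vartheta-(h+2Z)\sin\vartheta\cos\vartheta-W\cos^2\vartheta .
\end{equation}
We take the branch with $\vartheta\to-\arctan2$ at the centre, or $\vartheta\to0$ at the horizon. At each zero of $\eta$ we have $\dot\vartheta=1$. By Step 1, therefore, $\vartheta>n\pi-\frac\pi2$ for large $\rho$.

Define
\[
V_0=\begin{cases}(w,\,v)&\text{where } wv\leq0,\\ (w,\,v-w^2v/q)&\text{where } wv\geq0,\end{cases}
\qquad\quad
V_*=V_0-\frac{2\,\omega(V_0)}{r^2NG}\,(v,\dot v).
\]
Both vectors are continuous and piecewise smooth. On each descending or ascending interval, $V_0$ is a positive multiple of $(\phi,\dot\phi)$.

The angle of $(w,v)$ runs from $0$ at the inner end to $n\pi$ at infinity. The segment from $(w,v)$ to $V_0$ never contains the origin, and $V_0\to(-1)^n(1,-\frac12)$ by \eqref{eq-infinity}. So the angle of $V_0$ runs from $0$ to $n\pi+\arctan\frac12$.

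Since $\omega(v,\dot v)=0$, every point of the segment from $V_0$ to $V_*$ is the image of $V_0$ under a shear, and is thus non-zero. Moreover $V_*-V_0\to0$ at both ends. At the centre and at infinity this follows from \eqref{eq-centre} and \eqref{eq-infinity}, and at the horizon it holds because $NG\to\infty$. Hence the angle $\vartheta_*$ of $V_*$ also runs from $0$ to $n\pi+\arctan\frac12$.

\medskip
\noindent\textit{Step 3: $\vartheta\leq\vartheta_*$.} Where $v\neq0$ and $\omega\neq0$, the quotient
\[
k=\frac{v\eta}{\omega}=-\frac{v\cos\vartheta}{v\sin\vartheta+\dot v\cos\vartheta}
\]
has positive derivative with respect to $\vartheta$. This change of variable takes \eqref{eq-angle} to $\mathcal P[k]=0$. The value of $k$ on $V_0$ is $1/j$, so its value on $V_*$ is $k_*$. The zeros of $j$ are isolated, since $j$ is analytic on each interval and unbounded near the zeros of $w$. Lemma \ref{lem-riccati} therefore gives $\dot\vartheta_*\geq\mathcal A(\rho,\vartheta_*)$ almost everywhere.

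It follows that $F=\vartheta_*-\vartheta$ satisfies $\dot F\geq-c_1F$, where $-c_1$ is the mean of $\partial_\vartheta\mathcal A$ between the two angles. For a soliton, $F$ is positive near the centre, and so it stays positive. For a black hole, both angles tend to $0$ at the horizon, $Z$ and $W$ stay bounded, and $h\to\infty$. So $c_1>0$ near the horizon, and Lemma \ref{lem-sign} gives $F\geq0$.

\medskip
\noindent\textit{Step 4: conclusion.} By \eqref{eq-alternative}, $\vartheta$ has a limit at infinity. By Steps 2 and 3,
\[
n\pi-\tfrac\pi2\leq\lim_{\rho\to\infty}\vartheta\leq n\pi+\arctan\tfrac12 .
\]
In the second case of \eqref{eq-alternative} the limit would be $\frac\pi4$ modulo $\pi$, which is impossible. So the first case holds and the limit is $n\pi-\arctan2$. Hence $\eta$ has exactly $n$ zeros, and $c$ has the sign $(-1)^n$. Since $r\eta'=(\Pi+Z\eta)/N$, the theorem follows. \qed

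\subsection{Counting the unstable modes}

\begin{proof}[Proof of Theorem \ref{thm-B}]
The potential in \eqref{eq-L} is $2x^{-2}+O(1)$ at the centre, decays exponentially at the horizon, and tends to $0$ at infinity. So $L$ is essentially self-adjoint on compactly supported functions, its form domain is $H_0^1$, and its essential spectrum is $[0,\infty)$. Since $\partial_x=r^{-1}e^\tau\partial_\rho$, we have
\[
r^2e^{-2\tau}L=-\partial_\rho^2-h\,\partial_\rho+3w^2-1+2(\dot Z+hZ).
\]
Equations \eqref{eq-identities} and \eqref{eq-linear} now give
\[
L\eta=0,\qquad L(\sigma v)=-r^{-2}e^{2\tau}D\,\sigma v .
\]

The restrictions of $\sigma v$ to its $n$ nodal intervals lie in $H^1_0$, by \eqref{eq-centre}, \eqref{eq-horizon} and \eqref{eq-infinity}. Since $D>0$, the quadratic form of $L$ is negative definite on their span. On the other hand, $L$ has the positive solution $|\eta|$ on each nodal interval of $\eta$. So the form is non-negative on the functions that vanish at the $n$ zeros of $\eta$, a subspace of codimension $n$. By the min-max principle, $L$ has exactly $n$ negative eigenvalues.

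Finally, a solution of the zero-energy equation that is independent of $\eta$ grows like $x^{-1}$ at the centre, or like $|x|$ at the horizon. The solution $\eta$ itself is unbounded at infinity by Theorem \ref{thm-oscillation}.
\end{proof}

\section{Neighbourhood theorem and uniqueness}\label{sec-uniqueness}

\begin{theorem}[Neighbourhood theorem]\label{thm-neighbourhood}
Let $\bar p\in\mathscr R_n$, and let $p$ be sufficiently close to $\bar p$.
\begin{enumerate}
\item[(i)] If $p<\bar p$, then $p\in\mathscr E_n$.
\item[(ii)] If $p>\bar p$, then $p\notin\mathscr E_1\cup\dots\cup\mathscr E_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
In the variables $(w,\hat v,\varrho,\mu)$, with $\hat v=rw'$ and $\varrho=1/r$, the equations \eqref{eq-eym} read
\[
rw'=\hat v,\quad r\hat v'=\hat v-\frac{(1-\mu-\varrho^2q^2)\hat v+qw}\mu,\quad r\varrho'=-\varrho,\quad r\mu'=1-\mu-\varrho^2(2\mu\hat v^2+q^2).
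\]
This is an analytic autonomous system in $\log r$. The orbit of $\bar p$ converges to the equilibrium $((-1)^n,0,0,1)$, whose eigenvalues are $2,-1,-1,-1$. The unstable direction is spanned by $\mathbf n=(-1)^n(1,2,0,0)$. By the stable manifold theorem, the local stable manifold is the zero set of an analytic function $\Theta$ with $\mathrm d\Theta(\mathbf n)>0$. We work in a neighbourhood of the equilibrium in which $w\neq0$ and $\mu>0$.

Since $\delta\mu=-4\mu w'\eta/r$, Theorem \ref{thm-oscillation} gives $\delta(w,\hat v,\varrho,\mu)=Ar^2(\mathbf n+o(1))$. So for a large fixed radius $R$,
\begin{equation}\label{eq-transversal}
\Theta|_{r=R}=0\qquad\text{and}\qquad\partial_p\big(\Theta|_{r=R}\big)<0\qquad\text{at } p=\bar p .
\end{equation}
For $p$ close to $\bar p$, the orbit reaches $r=R$ with exactly $n$ zeros of $w$. It then passes close to the equilibrium and leaves along one half of the unstable manifold, determined by the sign of $\Theta$.

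If $p<\bar p$, this is the half tangent to $\mathbf n$, on which $|w|>1$. So the orbit escapes with no further zero of $w$.

If $p>\bar p$, it is the half tangent to $-\mathbf n$. So the solution reaches a point with $|w|<1$ and $wv<0$. It has not escaped before that point, since $\{|w|>1,\ wv>0\}$ is invariant. By \eqref{eq-maxima}, it cannot escape afterwards without another zero of $w$.
\end{proof}

\begin{theorem}\label{thm-chain}
For each $n\geq1$, the set $\mathscr R_n$ consists of a single point $p_n$. With $p_0=0$, we have $p_{n-1}<p_n$ and $(p_{n-1},p_n)\subset\mathscr E_n$.
\end{theorem}

\begin{proof}
Put $\mathscr R_0=\{0\}$. Let $n\geq1$ and $p\in\mathscr R_n$. By Theorem \ref{thm-neighbourhood} (i), $p$ is the right endpoint of a connected component of the open set $\mathscr E_n$. Denote the left endpoint of this component by $p^-$.

If $p^->0$, then by Theorem \ref{thm-class} it does not lie in $\mathscr C$, in $\mathscr O$, or in any $\mathscr E_i$. So it lies in some $\mathscr R_i$, and $i<n$ by Theorem \ref{thm-neighbourhood} (ii). Thus $p\mapsto p^-$ defines a map
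\[
\mathscr R_1\cup\dots\cup\mathscr R_n\longrightarrow\mathscr R_0\cup\dots\cup\mathscr R_{n-1}.
\]
It is injective, because two components with the same left endpoint overlap and hence coincide. By induction all these sets are finite, and comparing cardinalities gives $|\mathscr R_n|\leq|\mathscr R_0|=1$.

By (E), $\mathscr R_n$ is not empty, so it is a single point $p_n$. Injectivity now gives $p_n^-=p_{n-1}$ by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-A}]
The first two statements follow from Theorems \ref{thm-class} and \ref{thm-chain}. For $r_h>0$, the function $\Theta|_{r=R}$ is analytic in $(r_h,p)$. By \eqref{eq-transversal} and the implicit function theorem, its zero set is locally the graph of an analytic function of $r_h$. The corresponding orbits are regular and have $n$ zeros of $w$. By uniqueness, this function is $p_n=1-|w(r_h)|$.
\end{proof}

\section{Outlook}

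Our results do not cover the wormholes of \cite{So}. The phantom charge enters the constraint \eqref{eq-constraint} and varies with the shooting parameter, so the linearized equations no longer reduce to the planar system \eqref{eq-linear}. The counting argument of \S\ref{sec-uniqueness} is not tied to this reduction. What is missing for the uniqueness of symmetric wormholes is an analogue of Theorem \ref{thm-oscillation}.

\end{document}
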